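# The Picard variety of a smooth proper rigid space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Picard functor of a smooth proper rigid space, over any complete non-archimedean field, is representable. After a finite extension its reduced identity component is semi-abeloid, and the Néron–Severi group is finitely generated. No semistable model is assumed. The main tool is a non-archimedean, curved version of the bounded homotopy transfer used by Tu for moduli of holomorphic bundles.

## 1. Introduction

Let $K$ be a complete, nontrivially valued non-archimedean field, and let $C$ be its completed algebraic closure. Let $X$ be a smooth, proper, geometrically connected rigid space over $K$. Write $\mathbf{Pic}_X$ for the étale sheafification of $S\mapsto \operatorname{Pic}(X\times S)$ on all rigid $K$-spaces. An *abeloid variety* is a smooth proper connected rigid group. A *semi-abeloid variety* is an extension of an abeloid variety by a torus.

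It has been expected that $\mathbf{Pic}_X$ is always representable, with semi-abeloid identity component; see [HaLi, §1] and [He, §1]. For algebraic $X$ this follows from GAGA, and Bosch–Lütkebohmert treated abeloid $X$ [BL]. The best general results known to me are the following.

* Hartl and Lütkebohmert [HL] proved representability on smooth test spaces, the semi-abeloid structure, and finite generation of the Néron–Severi group. They assume that $K$ is discretely valued and that $X$ has a **strictly semistable formal model**. Potential existence of such a model is open in positive residue characteristic.
* Warner's thesis [Wa] gives representability in characteristic zero, without describing the identity component.
* Li [Li] proved that the identity component is proper if $X$ has a formal model with projective special fibre, granting representability.
* Over perfectoid extensions of $\mathbb Q_p$, Heuer represented the topologically $p$-torsion Picard functor (see [He, §1]).

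We settle the problem in general.

**Theorem A.**

1. *$\mathbf{Pic}_X$ is represented by a separated rigid group.*
2. *After a finite extension of $K$, the group $(\mathbf{Pic}^0_X)_{\rm red}$ is smooth and equals $E/\Lambda$, where*
$$0\to T\to E\to B\to 0$$
*is exact, $T=H^1(X_C,\mathbb Z)\otimes\mathbb G_m$ is a torus of rank $\tau$, $B$ is the generic fibre of a formal abelian scheme, and $\Lambda\subset E$ is a lattice of rank $\lambda\le\tau$. In particular it is an extension of an abeloid variety by $\mathbb G_m^{\tau-\lambda}$.*
3. *The group $\operatorname{NS}(X_C)=\operatorname{Pic}(X_C)/\mathbf{Pic}^0_X(C)$ is finitely generated.*

**Corollary B.** *If $K$ is a valued extension of $\mathbb Q_p$, then*
$$\dim H^1(X,\mathcal O)-\dim H^0(X,\Omega^1)=\tau-\lambda\ge0 .$$

Parts 2 and 3 are new without a hypothesis on models, and part 1 is new in characteristic $p$. Hansen and Li [HaLi] proved Corollary B over $p$-adic fields, assuming a strictly semistable model.

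**Method.** Tu [Tu, §2 and Appendix A], building on Kuranishi and Fukaya, transfers a Maurer–Cartan equation along a *bounded* contraction onto cohomology. This gives a convergent finite-dimensional family containing every small solution up to gauge. In §3 we do this for a Banach Čech complex. We allow parameters and a curvature term, so that we capture all *bounded* cocycles and not only the small ones.

Sections 4–6 supply the bounds, using semistable models that exist only étale locally. As a result, the Picard scheme of one formal model of $X$ suffices to build $\mathbf{Pic}^0_X$. The way a torus is attached to it follows [HL].

## 2. Conventions and quoted results

Until §8 we assume $K=C$. Let $k$ be the residue field and $\pi\in\mathcal O_C$ a pseudo-uniformizer. Points are classical unless stated otherwise. The notation $W\Subset W^*$ means relative compactness over $C$.

A *model* is an admissible formal model with reduced special fibre. For reduced quasi-compact separated spaces these are cofinal, since normalization is finite [BLR]. Their structure sheaf is the sheaf $\mathcal O^+$ of power-bounded functions. A line bundle on a model induces a *metric* on its generic fibre, meaning a norm on the fibre at each point. An isometric isomorphism of generic fibres extends to the model.

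We use standard facts from [BGR], Kiehl's finiteness theorem, and étale descent for coherent sheaves. We also use the theory of boundaries and properness in [Te1], and the following results.

**(Q1)** (Temkin [Te2, Thm. 3.4.1].) A smooth quasi-compact separated space has a quasi-compact étale cover with a strictly semistable model. This means a model that is Zariski locally étale over some $\operatorname{Spf}\mathcal O_C\langle x_0,\dots,x_n\rangle/(x_0\cdots x_r-a)$ with $a\neq0$.

**(Q2)** Every affinoid $\operatorname{Sp}A$ is the image of a smooth affinoid. Indeed, Gabber's weak local uniformization [ILO, Exp. II and VII] gives a proper surjection to $\operatorname{Spec}A$ that Zariski locally factors through regular $A$-schemes of finite type. Analytify and use quasi-compactness. See also [AHLS, Prop. 5.3.6].

**(Q3)** (Gabber–Ramero [GR, Cor. 5.4.42].) If $R$ is $\pi$-torsion-free and $\pi$-henselian, then $\operatorname{Pic}(R[1/\pi])=\operatorname{Pic}(\widehat R[1/\pi])$. Also $\operatorname{Pic}(R)=\operatorname{Pic}(\widehat R)$.

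**(Q4)** (Keeler [Ke, Thms. 1.4, 1.5], after Kleiman and Fujita.) Let $Y$ be projective over a noetherian ring, with an ample line bundle $\mathcal A$. Then $\operatorname{Pic}(Y)$ modulo numerical equivalence is finitely generated. There is an $n_0$ such that $H^q(Y,\mathcal N\otimes\mathcal A^n)=0$ for all $q>0$, all $n\ge n_0$ and all nef line bundles $\mathcal N$.

Fix $o\in X$. Then $\mathcal P:=\mathbf{Pic}_X$ is the functor of line bundles on $X\times S$ rigidified along $o\times S$. We write it additively.

**Lemma 2.1 (seesaw).** *For $L\in\mathcal P(S)$, the condition $L=0$ is represented by a closed subspace of $S$. This holds over any $K$, compatibly with field extension.*

*Proof.* By Kiehl's theorem, the cohomology of $L$ is locally on $S$ computed by a perfect complex in degrees $\ge0$, compatibly with base change. So there is a coherent module $\mathcal Q$ with $\operatorname{Hom}(\mathcal Q,M)=H^0(L\otimes M)$, and similarly $\mathcal Q'$ for $L^{-1}$.

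Let $S_0$ be cut out by their zeroth Fitting ideals. Any base change that trivializes $L$ factors through $S_0$. For $s\in S_0$ both $L_s^{\pm1}$ have nonzero sections, so $L_s$ is trivial. Thus $\mathcal Q|_{S_0}$ is locally cyclic with zero Fitting ideal, hence invertible. Local generators of its dual trivialize $L$. ∎

## 3. Bounded transfer with curvature

Let $W^*\to X$ be étale with $W^*$ affinoid. Let $W\Subset W^*$ be an affinoid subdomain that surjects onto $X$. Write $W_n$ and $W_n^*$ for the $(n+1)$-fold fibre products over $X$. They are smooth affinoids, and $W_1\Subset W_1^*$. Numerical subscripts on functions denote pullbacks, as in $g_{02}(w_0,w_1,w_2)=g(w_0,w_2)$. All norms are supremum norms.

A *presentation* of $L\in\operatorname{Pic}(X)$ consists of sections $s^i\in L(W^*)$ and $t^i\in L^{-1}(W^*)$, for $1\le i\le\nu$, with $\sum s^it^i=1$. Its matrix is
$$g=\big(t^i(w_0)s^j(w_1)\big)_{i,j}\in M_\nu(\mathcal O(W_1^*)).$$
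It satisfies $g_{01}g_{12}=g_{02}$. The idempotent $e=g_{00}$ has image $L|_{W^*}$, and $g$ is the descent datum.

**Theorem 3.1.** *Suppose the members of $\Sigma\subset\operatorname{Pic}(X)$ have presentations with $\nu$ fixed and $\|g\|$ bounded. Then there are affinoids $Z'\Subset Z$ and a line bundle on $X\times Z$ whose fibres over $Z'$ include all members of $\Sigma$.*

*Proof.* **The contraction.** The Čech complex $\mathcal C^n=\mathcal O(W_n)$, with differential $\partial$, computes $H^*(X,\mathcal O)$. This is finite-dimensional, so $\partial$ has closed image. Each $\mathcal C^n$ has a countable orthonormal basis, so its closed subspaces are complemented. We obtain a finite-dimensional subspace $\mathsf H\subset\mathcal C^1$, a bounded projection $p$ onto it, and bounded maps $h:\mathcal C^{n+1}\to\mathcal C^n$ such that
$$1=p+\partial h+h\partial\ \text{ on }\mathcal C^1,\qquad h\partial h=h .$$
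For a reduced affinoid $S$ these operators extend to $\mathcal O(W_n\times S)$ with the same norms.

Choose $c\ge1$ and $\rho,\epsilon<1$ in $|C^\times|$ such that $\|g\|\le\rho c$ for all our matrices and $\epsilon\|h\|<1$. Let $\delta\in|C^\times|$ be sufficiently small. The constants in $O(\delta)$ below depend only on $c$, $\|h\|$ and $\|p\|$.

**Approximate cocycles.** Restriction from $W_1^*$ to $W_1$ is completely continuous. So there is a finite-dimensional subspace $D\subset M_\nu(\mathcal C^1)$ such that each $g$ is within $\rho\delta/c$ of some $u(g)\in D$. Put
$$S=\{u\in D:\ \|u\|\le c,\ \ \|u_{01}u_{12}-u_{02}\|\le\delta\}.$$
Define $S'$ in the same way with the bounds $\rho c$ and $\rho\delta$. Expanding in orthonormal bases shows that these are Weierstrass domains in a polydisc, and that $S'\Subset S$. Every $u(g)$ lies in $S'$.

Let $u$ be the tautological matrix on $W_1\times S$. Since $u_{00}^2-u_{00}=O(\delta)$, the iteration $x\mapsto3x^2-2x^3$ converges to an idempotent $f=u_{00}+O(\delta)$ on $W\times S$. At the point $u(g)$, the matrix
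$$v=fe+(1-f)(1-e)=1+O(\delta)$$
satisfies $vev^{-1}=f$. Discard the components of $S$ containing no $u(g)$. Then $M=\operatorname{im}f$ is a line bundle.

Put $\phi=f_0uf_1=u+O(\delta)$, a map $M_1\to M_0$. An endomorphism of a line bundle is multiplication by its trace. Since $\phi_{01}\phi_{10}=f_0+O(\delta)$, the map $\phi$ is invertible, with inverse of norm $O(1)$. It follows that
$$\phi_{01}\phi_{12}=(1+\omega)\phi_{02},\qquad \omega=O(\delta).$$
So $(1+\alpha)\phi$, with $\|\alpha\|<1$, is a descent datum exactly when $\alpha$ solves the curved Maurer–Cartan equation
$$\partial\alpha+Q(\alpha)=0,\qquad Q(\alpha)=\alpha_{01}\alpha_{12}+\omega(1+\alpha_{01})(1+\alpha_{12}).\tag{1}$$

**Transfer.** Let $\mathbb B\subset\mathsf H$ be the ball of radius $\epsilon$, with tautological element $b$. We may assume $\|\omega\|\le\epsilon^2$. Then
$$\alpha\longmapsto b-hQ(\alpha)\tag{2}$$
is a contraction of the ball of radius $\epsilon$ in $\mathcal O(W_1\times S\times\mathbb B)$. Its fixed point $\tilde\alpha$ is the analogue of Tu's series $I_*(b)$.

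Let $Z\subset S\times\mathbb B$ be cut out by the coefficients of $\partial\tilde\alpha+Q(\tilde\alpha)$ in an orthonormal basis of $\mathcal C^2$. The datum $(1+\tilde\alpha)\phi$ descends $M$ to $X\times Z$. Define $Z'\Subset Z$ by the conditions $u\in S'$ and $\|b\|\le\rho\epsilon$.

**Completeness.** Let $L\in\Sigma$ have matrix $g$, and work at $u(g)$. The descent datum $v_0gv_1^{-1}$ defines $L$. It equals $(1+\alpha)\phi$ for a solution $\alpha=O(\delta)$ of (1).

A small $\xi\in\mathcal C^0$ gives an isomorphic datum through
$$1+\alpha^\xi=(1+\alpha)(1+\xi_0)(1+\xi_1)^{-1}.$$
Here $\alpha^\xi=\alpha-\partial\xi+q(\xi)$, where $q$ is an integral power series of order at least two in $\alpha,\xi_0,\xi_1$. By the contraction principle, $\xi=h(\alpha+q(\xi))$ has a solution $\xi=O(\delta)$. Since $h\partial\xi=\xi$, we get $h\alpha^\xi=0$. Therefore
$$\alpha^\xi=p\alpha^\xi+h\partial\alpha^\xi=b-hQ(\alpha^\xi),\qquad b:=p\alpha^\xi=O(\delta).$$
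Uniqueness of the fixed point of (2) gives $\alpha^\xi=\tilde\alpha(u(g),b)$. Thus $(u(g),b)$ lies in $Z'$, and the fibre there is $L$. ∎

## 4. Line bundles on semistable schemes

We need valuation rings of arbitrary rank, since they arise from adic points of $X$.

Let $V$ be a valuation ring with fraction field $F=V[1/a]$, where $0\ne a\in\mathfrak m_V$. Put
$$\mathcal T_{n,r}=\operatorname{Spec}V[x_0,\dots,x_n]/(x_0\cdots x_r-a).$$
Let $A$ be the local ring of an étale $\mathcal T_{n,r}$-scheme at a point $z$ of the closed fibre. Put $I=I(z)=\{i\le r:x_i(z)=0\}$.

The closed fibre of $\operatorname{Spec}A$ has generic points $\eta_i=(\mathfrak m_V,x_i)$ for $i\in I$. Each $A_{\eta_i}$ is essentially étale over a Gauss valuation ring. So it is a valuation ring with the same value group as $V$. Its valuation satisfies $v_i(x_j)=\delta_{ij}v(a)$ for $j\le r$. A *monomial* is a product of an element of $F^\times$ and integer powers of $x_0,\dots,x_r$.

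**Lemma 4.1.**

1. *$A=\{f\in A_F: v_i(f)\ge0\text{ for all }i\in I\}$.*
2. *Every unit of $A_F$ is a monomial times a unit of $A$.*
3. *$\operatorname{Pic}(A_F)=0$.*

*Proof.* (1) Let $f=g/c$ have all $v_i(f)\geq0$, where $g\in A$ and $c\in V$. By prime avoidance, $sg\in cA$ for some $s$ outside every $\eta_i$. This $s$ is a nonzerodivisor on the reduced ring $A/\mathfrak m_VA$, hence on $A/cA$ [EGA IV, 11.3.7]. So $f\in A$.

The ring $A_F$ is regular and noetherian, and (1) shows that it has no nontrivial idempotents. Thus $A$ is a normal domain.

(2) Let $f\in A_F^\times$ and let $i\ne j$ be in $I$. Put $\zeta=(\mathfrak m_V,x_i,x_j)$. The ring $A_\zeta/\eta_i$ is a discrete valuation ring with uniformizer $x_j$. Multiply $f$ by some $cx_j^m$ so that $v_i(f)=0$ and its residue is a unit of this ring. By (1), one of $f^{\pm1}$ lies in $A_\zeta$, and it is then a unit. Hence the original $f$ has $v_i(f)-v_j(f)\in\mathbb Zv(a)$. A monomial multiple of $f$ therefore has all $v_i=0$, and (1) applies.

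(3) The argument is in the spirit of the Ramanujam–Samuel theorem. We induct on $d=\dim A/\mathfrak m_VA$. If $d=0$, then $A_F$ is a field. Let $d>0$, and let $L$ be an invertible $A_F$-module.

*It suffices to trivialize $L$ over $A_F^{sh}$.* Let $f$ be a generator there. Choose $\ell_i\in L$ with $v_i(\ell_i/f)=0$, and put $M=L\cap\bigcap_i A_{\eta_i}\ell_i$.

The generizations of $\eta_i$ are $(0)$ and the primes $(\mathfrak p,x_i)$ for nonzero primes $\mathfrak p\subset V$. The corresponding quotients of $A$ are normal, so each has exactly one prime of $A^{sh}$ above it. Hence $A_{\eta_i}\otimes_AA^{sh}=(A^{sh})_{\eta_i}$. Flatness and (1) give $M\otimes_AA^{sh}=A^{sh}f$. So $M$ is free of rank one, and $L=M_F$ is trivial.

*A fibration in curves.* Let $w\in\mathcal T=\mathcal T_{n,r}$ be the image of $z$. If $|I|\ge2$, say $0,1\in I$, map $\mathcal T$ to $\mathcal T'=\mathcal T_{n-1,r-1}$ by $(x_0x_1,x_2,\dots,x_n)$. If $|I|=1$, we may assume $\mathcal T=\mathbb A^n_V$. Some coordinate of $w$ is then algebraic over the others, and we project to $\mathcal T'=\mathbb A^{n-1}_V$ by forgetting it.

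In both cases $w$ is a closed point of a one-dimensional fibre. The induction hypothesis applies above its image $w'$. It also applies at the one or two generic points $\xi$ of the fibre of $\operatorname{Spec}A$ over $w'$.

*A section in general position.* There is an $f\in L$ generating $L$ over each $(A_\xi)_F$. For one point $\xi$ this is the induction hypothesis.

Otherwise label the two points so that $x_0\in\xi_0$ and $x_1\in\xi_1$, and choose respective generators $f_0,f_1\in L$. Let $I'=I\setminus\{0,1\}$. If $I'\neq\emptyset$, apply (2) at the common generization $(\mathfrak m_V,x_j:j\in I')$ to arrange that $v_j(f_0/f_1)=0$ for $j\in I'$. Then (1) shows that $f=x_1^mf_0+x_0^mf_1$ works for large $m$.

*Conclusion.* Put $J=fL^{-1}\cap A$. We may assume $J\neq A$. Since $J$ lies in no $\xi$, the ring $A/J$ is quasi-finite over $\mathcal T'$ at $z$. So $A^{sh}/JA^{sh}$ is finite over $R=\mathcal O^{sh}_{\mathcal T',w'}$.

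Write $A^{sh}=D^h$, where $D$ is a local ring of $\mathcal T\times_{\mathcal T'}\operatorname{Spec}R$, and put $J_0=JA^{sh}\cap D$. The local ring $D/J_0$ is integral over $R$, hence henselian. Thus $A^{sh}/J_0A^{sh}=D/J_0$, which injects into $A^{sh}/JA^{sh}$. So $JA^{sh}=J_0A^{sh}$, and $(J_0)_F$ is invertible by faithful flatness.

Now $D_F$ is a localization of a polynomial ring $R_F[x]$. By induction $R_F$ is a filtered colimit of regular domains with trivial Picard group, and these are factorial. Hence $\operatorname{Pic}(D_F)=0$. So $L^{-1}\cong J_F$ is trivial over $A^{sh}_F$. ∎

Call an affine formal $\mathcal O_C$-scheme *elementary* if it has an étale chart as in (Q1), with $0<|a|<1$, such that every stratum $\{x_i=0:i\in I\}$ of its special fibre is nonempty and irreducible. Here $\emptyset\neq I\subset\{0,\dots,r\}$.

A strictly semistable formal scheme is covered by elementary opens. Near a closed point, absorb the invertible $x_i$ into another coordinate, and remove the components of strata that miss the point. For $m\in\mathbb Z^r$ write $x^m=x_1^{m_1}\cdots x_r^{m_r}$.

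**Lemma 4.2.** *Let $\mathfrak Z$ be elementary. Let $V$ be a $\pi$-adically complete valuation ring, faithfully flat over $\mathcal O_C$, and put $R=\mathcal O(\mathfrak Z)\widehat\otimes V$. Every invertible $R[1/\pi]$-module $L$ contains an invertible $R$-module $M$ with $M[1/\pi]=L$. Any other such lattice is $cx^mM$, with $c\in F^\times$ and a unique $m\in\mathbb Z^r$.*

*Proof.* By (Q3), $R$ is the completion of an étale $\mathcal T_{n,r}$-algebra $A$ such that $L$ descends to $A_F$. Localize $A$ at $1+\pi A$. Every maximal ideal $z$ then lies over a nonzero prime $\mathfrak p\subset V$, and Lemma 4.1 applies to $A_z$ over $V_{\mathfrak p}$. The ring $A$ is a domain, since $\operatorname{Spec}A/\pi$ is connected.

Let $z^*$ be the generic point of the smallest stratum of the closed fibre. The generic point of every stratum, over every $\mathfrak p\ne0$, specializes to $z^*$. Choose a generator $f^*$ of $L$ over $(A_{z^*})_F$. Using the valuations $v_i$ at $z^*$, put
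$$M=\{\ell\in L: v_i(\ell/f^*)\ge0\text{ for }0\le i\le r\}.$$

By Lemma 4.1, $L$ has a generator $f_z\in L$ over $(A_z)_F$ such that $f_z/f^*$ is a unit at the generic point of the stratum $I(z)$ over $\mathfrak p$. Part (1) of that lemma gives $M_z\subset A_zf_z$. Conversely, $f_z$ lies in $M$ after multiplication by high powers of the $x_i$ with $i\notin I(z)$, and by a suitable element of $V\setminus\mathfrak p$. These factors are units at $z$, so $M_z=A_zf_z$.

The same construction for $L^{-1}$ and $1/f^*$ gives $M'$ with $MM'=A$. So $M$ is invertible, and $M\otimes_AR$ is the required lattice.

Two lattices differ, after scaling, by an ideal $J\subset R$ such that $JJ'=\pi^nR$ for some ideal $J'$. Both ideals contain $\pi^n$, so they and this equation descend to $A$. At $z^*$ the ideal $J$ is generated by some $cx^m$. By Lemma 4.1(1) the same element generates it at every $z$. Finally $m$ is unique, because $v_i(cx^m)-v_0(cx^m)=m_iv(a)$. ∎

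## 5. Formal Picard groups and families

### The torus

Put $N=H^1(X,\mathbb Z)$. This group is the same for the rigid and Berkovich topologies. The Berkovich space of $X$ is compact and locally contractible [Be2]. So one finite affinoid cover $(X_j)$ trivializes all $\mathbb Z$-torsors on $X$. Hence $N$ is finitely generated, and it is torsion-free.

Put $T=N\otimes\mathbb G_m$. Cup product gives a homomorphism $T\to\mathcal P$. Let $\mathfrak T$ be the corresponding formal torus, with generic fibre $\overline T\subset T$. We only consider models $\mathfrak X$ of $X$ in which the $X_j$ come from formal opens.

### The groups attached to a model

The special fibre $\mathfrak X_s$ is proper, reduced and connected. Each $\mathfrak X/\pi^n$ descends to an Artinian local ring, so its Picard functor is a scheme [Ar]. The identity components form a formal group $\mathfrak G_{\mathfrak X}$, topologically of finite type and possibly not flat. Its generic fibre $G_{\mathfrak X}$ is quasi-compact and maps to $\mathcal P$.

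For a rigid group $G$, let $G^\circ$ be its reduced identity component. If $G$ is the generic fibre of a formal group $\mathfrak G$ topologically of finite type, then **$G^\circ$ has a smooth connected formal group model mapping to $\mathfrak G$**. Indeed, normalize $\mathfrak G$ in $G^\circ$. The result has reduced special fibre, so its formation commutes with products. It is therefore a flat group with reduced, hence smooth, special fibre.

**Lemma 5.1.** *The map $G_{\mathfrak X}\to\mathcal P$ is a monomorphism and an isomorphism on formal completions at $0$. The map $\overline T\to\mathcal P$ comes from a closed immersion $\mathfrak T\to\mathfrak G_{\mathfrak X}$.*

*Proof.* Suppose $\mathcal L\in\mathfrak G_{\mathfrak X}(\mathcal O_C)$ has trivial generic fibre. A trivializing section of supremum norm one reduces to a nonzero section of the numerically trivial bundle $\mathcal L_s$. On each irreducible component such a section is zero or nowhere zero. By connectedness it trivializes $\mathcal L$.

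On tangent spaces our map is the isomorphism $H^1(\mathfrak X,\mathcal O)[1/\pi]\to H^1(X,\mathcal O)$. So the kernel, which is closed by Lemma 2.1, is trivial.

A deformation of $\mathcal O_X$ over a finite local $C$-algebra $R$ is given by a cocycle in $1+\mathcal O\otimes\mathfrak m_R$, on the generic fibre of a finite affine cover of $\mathfrak X$. Since $\mathfrak m_R$ is nilpotent, the cocycle is integral for some finite $\mathcal O_C$-order in $R$. So it comes from $G_{\mathfrak X}(R)$.

Cocycles representing a basis of $N$ define $\mathfrak T\to\mathfrak G_{\mathfrak X}$. It suffices to show that its kernel is trivial over $k$. Let $R$ be a $k$-algebra, and suppose the cocycle of $\theta\in N\otimes R^\times$ is the coboundary of units $f_j$. Each irreducible component of $\mathfrak X_s$ is proper and carries no nontrivial Zariski $\mathbb Z$-torsor. So the $f_j$ are constant along irreducible components, hence locally constant by reducedness. Thus $\theta$ vanishes in $\check H^1((X_j),R^\times)$, which contains $N\otimes R^\times$. ∎

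Let $B_{\mathfrak X}$ be the generic fibre of $\mathfrak G_{\mathfrak X}/\mathfrak T$. Pushing out along $\overline T\subset T$ gives
$$0\to T\to E_{\mathfrak X}\to B_{\mathfrak X}\to0$$
and a homomorphism $E_{\mathfrak X}\to\mathcal P$. The map $-\log|\cdot|$ on $T$ extends to $\operatorname{trop}:E_{\mathfrak X}\to N_{\mathbb R}$. Its kernel is the open subgroup $G_{\mathfrak X}$, and preimages of boxes are quasi-compact.

The kernel $\Lambda_{\mathfrak X}$ of $E_{\mathfrak X}\to\mathcal P$ is closed and meets $G_{\mathfrak X}$ trivially. So it is étale and meets each quasi-compact set in finitely many points. Thus $\operatorname{trop}$ identifies it with a discrete subgroup of $N_{\mathbb R}$; this is what we mean by a lattice. Gluing preimages of small boxes produces a separated rigid group
$$P_{\mathfrak X}=E_{\mathfrak X}/\Lambda_{\mathfrak X}.$$
The map $P_{\mathfrak X}\to\mathcal P$ is a monomorphism and an isomorphism on formal completions at all points.

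### Families

**Proposition 5.2.** *Let $S$ be affinoid and $L\in\mathcal P(S)$. There are a model $\mathfrak X$ and a set $\Theta\subset T(C)$, bounded under $\operatorname{trop}$, such that*
$$L_s-L_{s'}\in\Theta+G^\circ_{\mathfrak X}(C)$$
*whenever $s$ and $s'$ lie in the same connected component of $S$.*

*Proof.* By (Q1) and (Q2), $S$ is covered by the images of finitely many generic fibres of elementary formal schemes. These images are closed in the Berkovich space of $S$. If two of them meet, they share a classical point, because the fibre product is a nonempty affinoid. Also $G^\circ_{\mathfrak X}$ grows when $\mathfrak X$ is refined. By chaining, we may assume that $S$ is the generic fibre of an elementary $\mathfrak Z$. We may also assume that $L$ is trivialized over a point $s_0$.

For an affinoid $U\subset X$ we have $\mathcal O^+(U\times S)=\mathcal O^+(U)\widehat\otimes\mathcal O(\mathfrak Z)$. Consider invertible lattices in $L(U\times S)$ over this ring. For an adic point $y\in X$, the ring $\varinjlim_{U\ni y}\mathcal O^+(U\times S)$ is $\pi$-henselian. Its completion is $\mathcal O(\mathfrak Z)\widehat\otimes V$, where $V=\widehat{k(y)^+}$.

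By (Q3) and Lemma 4.2, a lattice exists near $y$. Ideals containing a power of $\pi$ are unaffected by completion. So two lattices differ near $y$ by $cx^m$, with $c\in\mathcal O_{X,y}^\times$ and a unique $m$.

Normalize lattices by requiring that their restriction over $s_0$ be $\mathcal O^+$. The normalized lattices form a $\mathbb Z^r$-torsor on $X$, where $m$ acts by $(x/x(s_0))^m$. Let $(\mu_1,\dots,\mu_r)\in N^r$ be its class, and put
$$\theta=\pm\sum_j\mu_j\otimes\frac{x_j}{x_j(s_0)}\in T(S).$$
For the appropriate sign, the torsor of normalized lattices in $L-\theta$ is trivial. So $L-\theta$ has compatible lattices over a finite affinoid cover of $X$.

Choose a model $\mathfrak X$ in which this cover is formal. The lattices glue to a line bundle on $\mathfrak X\times\mathfrak Z$ that is trivial over $s_0$. It defines a map $\mathfrak Z\to\mathfrak G_{\mathfrak X}$. The generic fibre lands in $G^\circ_{\mathfrak X}$, since $S$ is reduced and connected. Take $\Theta=\theta(S)-\theta(S)$. ∎

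## 6. One model suffices

By (Q1), fix an étale surjection $U\to X$, where $U$ is the generic fibre of a finite disjoint union $\mathfrak U$ of elementary formal schemes. The images of the interiors need not cover $X$, so §3 does not apply to $U$ directly.

**Lemma 6.1.** *There is a pair $W\Subset W^*$ as in §3 such that $W^*$ has a finite affinoid cover whose members map to $U$ over $X$.*

*Proof.* We use Berkovich spaces. The map $U\to X$ is quasi-étale. So $U$ is a finite union of affinoid domains $U_i$, each a domain in a separated space $Y_i$ that is étale over $X$ in Berkovich's sense [Be1, §3].

Fix $y\in X$. Each $U_i$ is compact and has finitely many points over $y$. So for a small affinoid neighbourhood $D$ of $y$, each $U_i\times_XD$ lies in finitely many domains $D_{ij}\subset Y_i$ that are finite étale over $D$. Take a finite étale surjection $D^*\to D$ splitting all the $D_{ij}$. The preimages of the $U_i$ under the finitely many $D$-maps $D^*\to D_{ij}$ cover $D^*$ and map to $U$.

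Since $X$ has no boundary, $y$ has an affinoid neighbourhood $D'\Subset D$. Finitely many $D'$ cover $X$. Let $W^*$ be the disjoint union of the corresponding $D^*$, and let $W$ be the union of the preimages of the $D'$. ∎

Choose a model $\mathfrak W$ of $W^*$ in which this cover is formal. We take it to be the normalized blow-up of an open ideal of $\mathcal O^+(W^*)$. Since $\mathfrak U$ is affine, the local maps to $U$ extend to local maps from $\mathfrak W$ to $\mathfrak U$. Hence:

$(*)$ *If a metric on $L\in\operatorname{Pic}(X)$ is induced over $U$ by a line bundle on $\mathfrak U$, then it is induced over $W^*$ by a line bundle on $\mathfrak W$.*

Indeed, the local pullbacks induce the same metric, so they glue.

Let $\Sigma\subset\operatorname{Pic}(X)$ consist of the bundles having a metric that is induced over $W^*$ by a line bundle $\mathcal L$ on $\mathfrak W$ with $\mathcal L_s$ numerically trivial. This means degree zero on every complete curve of $\mathfrak W_s$.

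**Proposition 6.2.** *The set $\Sigma$ satisfies the hypothesis of Theorem 3.1.*

*Proof.* The blown-up ideal generates an invertible ideal $\mathcal A\subset\mathcal O_{\mathfrak W}$ containing some nonzero $\varpi\in\mathcal O_C$. The scheme $\mathfrak W_s$ is projective over a finitely generated $k$-algebra and has dimension $d=\dim X$. On it $\mathcal A$ is ample and globally generated. Take $n_0$ from (Q4), and put
$$n=n_0+d,\qquad m=n_0+(d+1)n.$$

The cohomology of a line bundle on $\mathfrak W$ is finitely generated over $\mathcal O^+(W^*)$ [Ul]. It is computed by a bounded complex of flat $\mathcal O_C$-modules. Suppose the higher cohomology vanishes on $\mathfrak W_s$. Descending induction and Nakayama's lemma then show that it vanishes on $\mathfrak W$ and that sections lift.

Let $\mathcal L$ be as in the definition of $\Sigma$, and put $\mathcal F=\mathcal L\otimes\mathcal A^n$. By Castelnuovo–Mumford regularity, $\mathcal F_s$ is globally generated. Since $k$ is infinite, $d+1$ sections suffice. Lift them to generators $s^0,\dots,s^d$ of $\mathcal F$.

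Twist their exact Koszul complex by $\mathcal A^m$. Its terms are sums of bundles $\mathcal L^{-j}\otimes\mathcal A^{m-jn}$ with $0\le j\le d+1$. These are acyclic, so the complex of global sections is exact. Thus
$$\varpi^m=\sum_i s^i\tilde t^{\,i},\qquad \tilde t^{\,i}\in H^0(\mathfrak W,\mathcal L^{-1}\otimes\mathcal A^{m-n}).$$
Put $t^i=\varpi^{-m}\tilde t^{\,i}$. In the given metric, $|s^i|\le1$ and $|t^i|\le|\varpi|^{-m}$. The metric comes from $X$, so the matrix of this presentation has $\|g\|\le|\varpi|^{-m}$. ∎

**Lemma 6.3.** *For every model $\mathfrak X$ we have $G^\circ_{\mathfrak X}(C)\subset\Sigma$.*

*Proof.* Let $\mathfrak Y$ be an elementary open, with $r=0$, of the smooth connected model of $G^\circ_{\mathfrak X}$. Its special fibre is dense, so any $L\in G^\circ_{\mathfrak X}(C)$ equals $y_1-y_0$ with $y_0,y_1\in\mathfrak Y(\mathcal O_C)$. Let $\mathcal N$ be the universal bundle on $\mathfrak X\times\mathfrak Y$. Give $L$ the metric induced by $\mathcal N_{y_1}\otimes\mathcal N_{y_0}^{-1}$.

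The components of $\mathfrak U\times\mathfrak Y$ are elementary. By Lemma 4.2, the pullback of the generic fibre of $\mathcal N$ extends to a line bundle $\mathcal M$ on $\mathfrak U\times\mathfrak Y$. Over each point of $U$, the metrics of $\mathcal M$ and $\mathcal N$ differ by a constant, by the uniqueness in Lemma 4.2 for $\mathfrak Y$. So $\mathcal M_{y_1}\otimes\mathcal M_{y_0}^{-1}$ induces the metric of $L$ over $U$.

By $(*)$, a line bundle $\mathcal L$ on $\mathfrak W$ induces this metric. On a model dominating $\mathfrak W$ and mapping to $\mathfrak X$, the pullbacks of $\mathcal L$ and $\mathcal N_{y_1}\otimes\mathcal N_{y_0}^{-1}$ agree. The latter is numerically trivial on the special fibre. The map to $\mathfrak W_s$ is proper and surjective, so $\mathcal L_s$ is numerically trivial too. ∎

**Proposition 6.4.** *There are a model $\mathfrak X$ and a bounded set $\Theta\subset T(C)$ such that*
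$$G^\circ_{\mathfrak X'}(C)\subset\Theta+G^\circ_{\mathfrak X}(C)\quad\text{for every model }\mathfrak X'.$$

*Proof.* Put $\mathcal H=\bigcup_{\mathfrak X'}G^\circ_{\mathfrak X'}(C)$. By Lemma 6.3, Proposition 6.2 and Theorem 3.1, all members of $\mathcal H$ occur in one family over an affinoid $Z$. Apply Proposition 5.2 to this family. On each component of $Z$ where a member of $\mathcal H$ occurs, choose one such member. Refine $\mathfrak X$ so that $G^\circ_{\mathfrak X}$ contains these finitely many bundles. ∎

The conclusion persists when $\mathfrak X$ is refined.

## 7. Proof of Theorem A over $C$

Fix $\mathfrak X$ as in Proposition 6.4, and put $P=P_{\mathfrak X}$.

**Representability.** Let $S$ be a connected affinoid, and let $L\in\mathcal P(S)$ have one fibre in $P(C)$. By Propositions 5.2 and 6.4, all its fibres lie in one quasi-compact open $\Omega\subset P$.

By Lemma 2.1, $\Gamma=S\times_{\mathcal P}\Omega$ is closed in $S\times\Omega$, hence quasi-compact. The monomorphism $\Gamma\to S$ is bijective on points and an isomorphism on completed local rings. So it identifies each affinoid open of $\Gamma$ with an affinoid subdomain of $S$ [BGR, §§7.3.3, 8.2.1]. Finitely many of these cover $S$, so $\Gamma\cong S$. Thus $L\in P(S)$.

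It follows that $\mathcal P$ is the disjoint union of the translates of $P$ indexed by $\operatorname{Pic}(X)/P(C)$.

**Structure.** We first show that $P$ has no boundary. Let $\Omega\subset P$ be an affinoid open. The universal bundle has a presentation over the affinoid $W^*\times\Omega$, so its fibres have bounded presentations. Theorem 3.1 gives $Z'\Subset Z$ and a map $Z\to\mathcal P$ such that the image of $Z'$ contains $\Omega(C)$.

By compactness and density, this image contains every Berkovich point of $\Omega$. A morphism to a separated space sends interior points to interior points [Te1]. So $P$ has no boundary.

The same then holds for its covering $E_{\mathfrak X}$ and for the image $B_{\mathfrak X}$ of that covering. Since $B_{\mathfrak X}$ is quasi-compact and separated, it is proper. So the smooth formal group model of $B=B^\circ_{\mathfrak X}$ is a formal abelian scheme. Let $E\subset E_{\mathfrak X}$ be the preimage of $B$, and put $\Lambda=\Lambda_{\mathfrak X}\cap E$. Then
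$$(\mathbf{Pic}^0_X)_{\rm red}=E/\Lambda .$$

Choose a decomposition $T=T'\times T''$ with $\dim T''=\lambda$, such that $\operatorname{trop}(\Lambda)$ projects isomorphically onto a full lattice in the real cocharacter space of $T''$. Then $E/\Lambda$ is an extension of the abeloid variety $(E/T')/\Lambda$ by $T'\cong\mathbb G_m^{\tau-\lambda}$.

**The Néron–Severi group.** Let $\Pi$ be the group of pairs $(L,\mathcal M)$, where $L$ is a line bundle on $X$ and $\mathcal M$ extends $L|_U$ to $\mathfrak U$. By Lemma 4.2, $\Pi$ surjects onto $\operatorname{NS}(X)$.

By (Q1), cover $U\times_XU$ by finitely many étale maps from spaces with elementary models. On the $l$-th model the two pullbacks of $\mathcal M$ differ by some $c_lx^{m_l}$. The exponents $(m_l)$ define a homomorphism from $\Pi$ to a finitely generated group. Let $\Pi_1$ be its kernel.

For an element of $\Pi_1$, the ratio of the two metrics on $U\times_XU$ is a locally constant cocycle. Let $Z^1$ be the finitely generated free group of locally constant $\mathbb Z$-valued Čech $1$-cocycles for $U\to X$. Since $|C^\times|$ is torsion-free, our cocycle lies in $Z^1\otimes|C^\times|$. It therefore lifts to a point of the torus $Z^1\otimes\mathbb G_m$.

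By descent this torus parametrizes line bundles on $X$, and it maps to $\mathbf{Pic}^0_X$. Twisting by the inverse of the lift makes the metric descend to $X$. So $\Pi_1$ has the same image in $\operatorname{NS}(X)$ as its subgroup $\Pi_2$ of pairs whose metric descends.

By $(*)$, $\Pi_2$ maps to $\operatorname{Pic}(\mathfrak W_s)$ modulo numerical equivalence. This group is finitely generated by (Q4), and the kernel maps into $\Sigma$. By Proposition 6.2 and Theorem 3.1, $\Sigma$ has finite image in $\operatorname{NS}(X)$. Hence $\operatorname{NS}(X)$ is finitely generated. ∎

## 8. Arbitrary ground fields

Descent along a finite extension is effective for the separated paracompact spaces used here. For Galois extensions this is [CT, §1.2]. For purely inseparable extensions every affinoid open is stable under the descent datum, and affinoid algebras descend. So we may assume that $X$ has a $K$-point, and use the rigidified functor $\mathcal P$.

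Finitely generated open ideals over $\mathcal O_C$ are defined over finite extensions of $K$. By the reduced fibre theorem [BLR], a refinement of the model in Proposition 6.4 is therefore defined over a finite extension $K'$. After enlarging $K'$, so are the cover $(X_j)$ and the cocycles defining $T$.

The construction of $E_{\mathfrak X}\to\mathcal P$ now works over $K'$ and commutes with extension to $C$. Its kernel is étale, with finitely generated group of geometric points. After another finite extension the kernel is constant, and $P$ is defined over $K'$.

Let $S$ be a $K'$-affinoid mapping to $\mathcal P$. By Lemma 2.1, $S\times_{\mathcal P}P$ is a rigid space. By §7 its map to $S$ is an open and closed immersion after extension to $C$, hence already over $K'$. So the identity component $P^0$ is an open and closed subfunctor of $\mathcal P_{K'}$.

Every nonempty affinoid has a point over a finite extension. Thus $\mathcal P$ is a disjoint union of open and closed subfunctors indexed by the Galois orbits in $\mathcal P(\overline K)/P^0(\overline K)$. Each becomes a finite union of translates of $P^0$ over a finite extension, so it is representable by descent. This proves part 1.

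After a further finite extension, the reduced identity component of $B_{\mathfrak X}$ and its smooth model are defined over the ground field. This gives part 2. Part 3 was proved in §7. ∎

**Proof of Corollary B.** We follow the count in [HaLi], working over $C$. In characteristic zero $\mathbf{Pic}_X$ is smooth, so
$$\dim H^1(X,\mathcal O)=\dim B+\tau .$$
By Kummer theory and finite generation of $\operatorname{NS}(X_C)$, the group $H^1_{\text{ét}}(X_C,\mathbb Z_p(1))$ is the Tate module of $E/\Lambda$. Its rank is $2\dim B+\tau+\lambda$. By degeneration of the Hodge–Tate spectral sequence [BMS, Thm. 13.3], this rank also equals $\dim H^1(X,\mathcal O)+\dim H^0(X,\Omega^1)$. Hence $\dim H^0(X,\Omega^1)=\dim B+\lambda$. ∎
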